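\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{ddd}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{exa}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Pic}{\mathrm{Pic}}

\title{Irrational Poincar\'e series of configuration spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{On the results of the paper}

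This paper decides in which dimensions the Betti numbers of the configuration spaces of a manifold must have a rational generating function. All manifolds will be smooth, connected and without boundary, and their total rational homology will be finite-dimensional. Singular (co)homology has coefficients in $\Q$.

Let $B_k(M)$ be the space of $k$-element subsets of a manifold $M$. We consider the Poincar\'e series and the series of total Betti numbers
$$P_M(s,t):=\sum_{i,k\ge0}\dim H_i(B_k(M))\,s^it^k\ ,\qquad P_M(t):=P_M(1,t)\ .$$
The series $P_M(s,t)$ is known to be rational for odd-dimensional manifolds \cite{BCT} and for surfaces \cite{DCK}. We show that there are no further dimensions with this property.

\begin{theorem}\label{main}
For every even $d\ge4$ there is a closed oriented $d$-manifold $M$ such that neither $P_M(t)$ nor $P_M(s,t)$ is a rational function. The unit circle is a natural boundary of $P_M(t)$. For $d\ge 8$ one can take $M$ simply connected.
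\end{theorem}

For these manifolds the total Betti number of $B_k(M)$ grows polynomially in $k$, but it is not eventually quasi-polynomial. It does not even satisfy a linear recursion with polynomial coefficients, since the generating function of such a sequence has only finitely many singularities. Moreover $\bigoplus_kH_*(B_k(M))$ cannot be generated from finitely many classes by finitely many graded-commuting operations which raise the number of points.

\bigskip

The paper has three parts and an appendix. The first part is algebraic. Section \ref{model} recalls the complex which calculates $H_*(B_k(M))$ from the cup product of $M$. In Section \ref{reduction} we separate off the contributions of the unit and of the top class.

In the second part we study the remaining complex in the case where the cup product is given by a $4\times4\times4$ tensor. Such a tensor also defines a K3 surface, which we describe in Section \ref{quartic}. In Section \ref{tensor} we express the homology of the complex through the cohomology of this surface, twisted by line bundles. We deduce that an asymptotic coefficient of its Poincar\'e series is irrational.

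The third part contains the manifolds. Theorem \ref{main} is proved in Section \ref{closed}. In Section \ref{open} we calculate $P_M(t)$ exactly for an open manifold. We now use this example to explain the mechanism and to compare it with earlier work.

\subsection{The case of an open four-manifold}

The homology of configuration spaces is very regular in several respects. For fixed $i$ the Betti number $\dim H_i(B_k(M))$ is eventually constant \cite{McD}, \cite{Ch}, \cite{RW}. Hence every coefficient of $s^i$ in $P_M(s,t)$ is a rational function of $t$. At the other end of the range of degrees, Knudsen, Miller and Tosteson \cite{KMT} found that the Betti numbers for even-dimensional $M$ are eventually quasi-polynomial in $k$.

The whole series has been determined in two situations. If $M$ has odd dimension, then $H_*(B_k(M))$ is the $k$th graded symmetric power of $H_*(M)$ by B\"odigheimer, Cohen and Taylor \cite{BCT}. For surfaces, Drummond-Cole and Knudsen \cite{DCK} gave closed formulas for all Betti numbers. In both cases $P_M(s,t)$ is rational. In general even dimensions there is an explicit complex, due to F\'elix and Thomas \cite{FT} and Knudsen \cite{Kn}. Its underlying algebra is finitely generated and has a rational Poincar\'e series. To our knowledge it has remained open whether the same is true of its homology.

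The following formula shows what can go wrong.

\begin{theorem}\label{explicit}
There is an open oriented $4$-manifold $M$ with
\begin{multline*}
P_M(t)=\frac{(1+t)(1+t^2)^{10}}{(1-t)^{14}}\Big(\frac1{(1-t)^4}+\frac{t^4}{(1-t^2)^4}\\
+2\sum_{n,\nu\ge1}\big|n^2-3n\nu+\nu^2+1\big|\,t^{\,n+2\nu-4}\Big)\ .
\end{multline*}
This series is not rational. The same series occurs in every even dimension $d\ge4$.
\end{theorem}

The number $2(n^2-3n\nu+\nu^2+1)$ is the Euler characteristic of a line bundle on a K3 surface. The cohomology of this line bundle sits in a single degree. That degree jumps when $n/\nu$ crosses one of the values $(3\pm\sqrt5)/2$, which correspond to the boundary of the ample cone. This accounts for the absolute value, and hence for the irrationality.

Several ingredients of this picture come from elsewhere. The idea of producing irrational asymptotics from an irrational ample cone is due to Cutkosky \cite{Cu}, see also \cite{CS}, and \cite{Ku} for higher cohomology. The surface goes back to Cayley \cite{Ca} and has been studied in \cite{Og}, \cite{FGGL}. Multiplication and differentiation operators on the complex of \cite{Kn} are used in \cite{KMT} in order to prove regularity. Our contribution is to show that the product of even with odd cohomology classes couples these two kinds of operators, and that this brings the surface into the homology of $B_k(M)$.

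We do not decide the rationality question for simply connected $6$-manifolds or for smooth projective varieties.

\part{Configuration spaces via commutative algebras}

\section{The complex of an algebra}\label{model}

In this section we recall the algebraic model and fix notation. By an \emph{algebra} we mean a finite-dimensional $\Z/2$-graded, graded-commutative $\Q$-algebra, not necessarily with a unit.

\begin{ddd}
For an algebra $A$ let $C(A)$ be the free unital graded-commutative $\Q$-algebra on symbols $p_a$ and $q_a$ which depend linearly on $a\in A$. The symbol $p_a$ has weight $1$ and the parity of $a$. The symbol $q_a$ has weight $2$ and the opposite parity. We define the operators
$$D:=\frac12\sum_{a,b}q_{ab}\,\partial_b\partial_a\ ,\qquad \delta:=\sum_aq_a\,\partial_a\ .$$
Here $a,b$ run over a homogeneous basis of $A$, and $\partial_a$ is the left derivative with respect to $p_a$.
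\end{ddd}

The operators $q_a$ and $\partial_b$ all commute in the graded sense, and $D$ and $\delta$ are odd. Therefore $D^2=\delta^2=D\delta+\delta D=0$. The operator $D$ preserves the weight, while $\delta$ raises it by one.

We write $\cH(A)$ for the homology of $(C(A),D)$ and $P_A(t)$ for its Poincar\'e series with respect to the weight. We write $h_A(t)$ for the Poincar\'e series of the homology of $(\cH(A),\delta)$. Since $C(A)$ has $\dim A$ even generators, we have
\begin{equation}\label{trivial}
0\le h_A(t)\le P_A(t)=O\big((1-t)^{-\dim A}\big)\ .
\end{equation}
Here and below, estimates and limits of series refer to real $t\in(0,1)$ and to $t\to1$.

\begin{theorem}[{Knudsen \cite[Theorem 1.1]{Kn}}]\label{knudsen}
Let $M$ be an oriented manifold of even dimension $d$, and let $A:=H_c^*(M)$ be its compactly supported cohomology. Then $H_*(B_k(M))$ is isomorphic to the part of weight $k$ of $\cH(A)$. The homological degrees of $p_a$ and $q_a$ are $d-|a|$ and $2d-1-|a|$. In particular $P_M(t)=P_A(t)$.
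\end{theorem}

In \cite{Kn} the complex appears as the Chevalley--Eilenberg complex of the tensor product of $H_c^{-*}(M)$ with the free graded Lie algebra on one generator $\iota$ of degree $d-1$. Our $p_a$ and $q_a$ are, up to sign, the suspensions of $a\otimes\iota$ and $a\otimes[\iota,\iota]$.

The next observation tells us where to look for irrational series.

\begin{prop}
If in Theorem \ref{knudsen} the product of every even with every odd element of $A$ vanishes, then $P_M(s,t)$ is rational.
\end{prop}
\begin{proof}
The symbols $q_a$ with $a$ odd do not occur in $D$ and split off as a polynomial tensor factor. The remaining complex is the tensor product of the polynomial ring on the $p_a$ with $a$ even and a finite-dimensional exterior algebra. Its graded dual is a complex of finitely generated bigraded modules over the polynomial ring on the corresponding $\partial_a$. So its homology has a rational Hilbert series.
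\end{proof}

\section{The unit and the top class}\label{reduction}

The cohomology of a closed manifold has two kinds of products which cannot be avoided, namely those with the unit and those into the top degree. The two lemmas of this section remove them.

\begin{lem}\label{unit}
Let $A=\Q1\oplus A^\circ$ be obtained from an algebra $A^\circ$ by adjoining a unit. Then
$$P_A(t)=\frac{(1+t^2)P_{A^\circ}(t)+2t\,h_{A^\circ}(t)}{1+t}\ .$$
\end{lem}
\begin{proof}
Let $D^\circ$ and $\delta^\circ$ be the operators of $C^\circ:=C(A^\circ)$. We have
$$C(A)=\Q[p_1]\otimes\Lambda[q_1]\otimes C^\circ\ ,\qquad D=D^\circ+\partial_1\delta^\circ+\tfrac12q_1\partial_1^2\ .$$
The subspace $C^\circ\oplus p_1C^\circ$ is a subcomplex. The quotient is acyclic, since $q_1\partial_1^2$ maps $p_1^2\,\Q[p_1]\otimes C^\circ$ bijectively onto its subcomplex $q_1\Q[p_1]\otimes C^\circ$. The complex $C^\circ\oplus p_1C^\circ$ is the cone of $\delta^\circ$.

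Let $r_k$ be the rank of $\delta^\circ$ on the part of weight $k$ of $\cH(A^\circ)$, and put $r:=\sum_kr_kt^k$. Then
$$P_A=(1+t)P_{A^\circ}-2t\,r\ ,\qquad P_{A^\circ}=h_{A^\circ}+(1+t)\,r\ .$$
Eliminating $r$ gives the formula.
\end{proof}

\begin{exa}
For $A=H^*(S^2)$ we have $P_{A^\circ}=(1+t^2)/(1-t)$ and $h_{A^\circ}=1$. The lemma gives the familiar series $1+2t+t^2+2t^3+2t^4+\dots$.
\end{exa}

\begin{lem}\label{top}
Let $A^\circ$ be an algebra with a homogeneous basis which contains three distinct even elements $\omega,e,e'$. Assume that $ee'=\omega$, and that all other products of $\omega$, $e$ or $e'$ with basis elements vanish. For $\bar A:=A^\circ/\Q\omega$ we then have
$$P_{A^\circ}(t)=(1+t)\,P_{\bar A}(t)\ ,\qquad h_{A^\circ}(t)\le\frac{2\,h_{\bar A}(t)}{1-t}\ .$$
\end{lem}
\begin{proof}
Let $\bar D$ and $\bar\delta$ be the operators of $\bar C:=C(\bar A)$. Using the basis we write
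$$C(A^\circ)=\Q[p_\omega]\otimes(\bar C\oplus q_\omega\bar C)\ ,\qquad D=\bar D+q_\omega\Delta\ ,\qquad\delta=\bar\delta+q_\omega\partial_\omega\ .$$
Here $\Delta=\partial_e\partial_{e'}+\Delta'$, where $\Delta'$ is an even quadratic expression in the remaining derivatives. It commutes with $\bar D$ and $\bar\delta$.

Since $\bar D$ involves neither $\partial_e$ nor $\partial_{e'}$, the ideal $I:=p_ep_{e'}\bar C$ is a subcomplex. Let $J:\bar C\to I$ be the bijection given by integration in $p_e$ and $p_{e'}$. Then $\Delta J=1+J\Delta'$. This operator is bijective because $\Delta'$ is locally nilpotent and commutes with $J$. Hence $\Delta:I\to\bar C$ is an isomorphism of complexes, of weight $-2$.

It follows that $\bar C=\ker\Delta\oplus I$, and that $I\oplus q_\omega\bar C$ is acyclic. We obtain
$$\cH(A^\circ)\cong\Q[p_\omega]\otimes H(\ker\Delta)$$
and a short exact sequence
\begin{equation}\label{ses}
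0\to H(\ker\Delta)\to\cH(\bar A)\xrightarrow{\ \Delta\ }\cH(\bar A)\to0\ .
\end{equation}
Thus $P_{A^\circ}=(1-t)^{-1}(1-t^2)P_{\bar A}$, which is the first assertion.

The operator $q_\omega\partial_\omega$ takes values in the acyclic summand. So $\delta$ acts on $\cH(A^\circ)$ as $1\otimes\bar\delta$. The sequence \eqref{ses} is compatible with $\bar\delta$. By the long exact sequence, the Poincar\'e series of the $\bar\delta$-homology of $H(\ker\Delta)$ is coefficientwise at most $(1+t^3)h_{\bar A}$. This implies the second assertion.
\end{proof}

\part{Line bundles on a quartic surface}

\section{Determinantal quartics}\label{quartic}

In this section we describe the surface and calculate the cohomology of the line bundles we need. The construction is Cayley's, see \cite{FGGL}. We include the arguments since we need a tensor with integer entries and make no assumption on the Picard number. Varieties are taken over $\C$.

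An array $T=(T_{ijk})_{1\le i,j,k\le4}$ of integers defines the trilinear form $\sum T_{ijk}\,y_iz_jx_k$ in the variables $x\in V_0$, $y\in V_1$, $z\in V_2$, where $V_r:=\C^4$ for $r\in\Z/3$. Inserting a vector of $V_r$ gives a bilinear form on $V_{r+1}\times V_{r-1}$. Let $Y_r\subseteq\PP(V_r)$ be the zero scheme of its determinant.

\begin{ddd}
We call $T$ good if $Y_0$, $Y_1$ and $Y_2$ are smooth quartic surfaces.
\end{ddd}

Good tensors exist. Indeed, the singular locus of the determinantal hypersurface in $\PP^{15}$ consists of the matrices of rank at most $2$ and has codimension $4$ in $\PP^{15}$. By Bertini's theorem each of the three conditions holds on a non-empty Zariski open set of complex tensors. The integer tensors are Zariski dense. We fix a good $T$ for the rest of the paper.

At a point of $Y_r$ the bilinear form has rank exactly $3$, for otherwise the gradient of the determinant would vanish. Its left and right kernels define morphisms $Y_r\to Y_{r+1}$ and $Y_r\to Y_{r-1}$. The morphisms $Y_r\to Y_{r+1}$ and $Y_{r+1}\to Y_r$ are mutually inverse: the graph of each consists of the pairs of vectors whose insertion into $T$ gives the zero linear form.

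We set $Y:=Y_0$, which is a K3 surface. By composing $|n|$ of these morphisms, in the direction given by the sign of $n$, we get isomorphisms $\varphi_n:Y\to Y_{n\bmod3}$ for $n\in\Z$. The classes
$$L_n:=\varphi_n^*\cO(1)\in\Pic(Y)$$
are ample. In particular $L_0=\cO_Y(1)$, and $L_1$ and $L_{-1}$ are dual to the kernel line bundles in $V_1$ and $V_2$. We write $\Pic(Y)$ additively and let $\Lambda$ be the subgroup generated by $L_0$ and $L_1$.

\begin{lem}\label{lattice}
We have $L_{n-1}+L_{n+1}=3L_n$, $L_n^2=4$ and $L_n\cdot L_{n+1}=6$. If $L\in\Lambda$ satisfies $L^2>0$, then $L$ or $-L$ is ample.
\end{lem}
\begin{proof}
On $Y_r$ the adjugate matrix has rank one everywhere, and it is the tensor product of two kernel vectors. Its entries are cubic forms without common zero on $Y_r$. Hence the pull-back of $\cO(1,1)$ along $Y_r\to\PP(V_{r+1})\times\PP(V_{r-1})$ is $\cO(3)$. This gives the recursion. We have $L_n^2=4$ since the $Y_r$ are quartics. Squaring $L_{n-1}=3L_n-L_{n+1}$ yields $L_n\cdot L_{n+1}=6$. So $\Lambda$ is a lattice of signature $(1,1)$.

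By the recursion $L_n=\lambda^nE_++\lambda^{-n}E_-$ for a basis $E_\pm$ of $\Lambda\otimes\R$, where $\lambda:=(3+\sqrt5)/2$. Since $L_n^2=4$ for all $n$, we get $E_\pm^2=0$ and $E_+\cdot E_-=2$. A class of positive square is therefore, up to sign, a combination of $E_+$ and $E_-$ with positive coefficients. Such a class lies in the cone spanned by two consecutive $L_n$ and is thus ample.
\end{proof}

For a sheaf or a complex of sheaves we write $h^p$ for the dimension of the $p$th (hyper)cohomology, and $h^*:=\sum_ph^p$.

\begin{prop}\label{lines}
For $L\in\Lambda$ we have $h^*(L)=|2+L^2/2|$. If $L\ne0$, then $h^p(L)\neq0$ for at most one $p$.
\end{prop}
\begin{proof}
The case $L=0$ is clear. For $L\ne0$ it suffices to prove the second assertion, since $\chi(L)=2+L^2/2$ by Riemann--Roch. The form $4(a^2+3ab+b^2)$ of $\Lambda$ has no non-trivial rational zero, so $L^2\ne0$.

If $L^2>0$, we apply Lemma \ref{lattice}, Kodaira vanishing and Serre duality. If $L^2<0$, then $L$ is orthogonal to a class in $\Lambda$ of positive square, and hence to an ample class. So neither $L$ nor $-L$ has a non-zero section, and $h^0(L)=h^2(L)=0$.
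\end{proof}

For later use we note that $L_1\cdot L_{-1}=14$, and consequently
\begin{equation}\label{square}
(\mu L_1+\nu L_{-1}-nL_0)^2=4\,Q(n,\mu,\nu)\ ,
\end{equation}
where $Q(n,\mu,\nu):=n^2-3n(\mu+\nu)+\mu^2+7\mu\nu+\nu^2$.

\section{The complex of a tensor}\label{tensor}

\begin{ddd}\label{core}
Let $K$ be the $24$-dimensional algebra with odd basis elements $u_i,v_j,u_i',v_j'$ and even basis elements $w_k,w_k'$, where $1\le i,j,k\le4$. Up to commutativity, its only non-zero products of basis elements are among
\begin{equation}\label{products}
u_iv_j=\sum_kT_{ijk}w_k'\ ,\qquad u_iw_k=\sum_jT_{ijk}v_j'\ ,\qquad v_jw_k=\sum_iT_{ijk}u_i'\ .
\end{equation}
\end{ddd}

We introduce the commuting even operators $x_k:=\partial_{w_k}$, $y_i:=q_{u_i'}$ and $z_j:=q_{v_j'}$. The differential of $C(K)$ is
\begin{equation}\label{diff}
D=\sum_if_i\,\partial_{u_i}+\sum_jg_j\,\partial_{v_j}+\sum_{i,j,k}T_{ijk}\,q_{w_k'}\partial_{v_j}\partial_{u_i}\ ,
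\end{equation}
where $f_i:=\sum_{j,k}T_{ijk}z_jx_k$ and $g_j:=\sum_{i,k}T_{ijk}y_ix_k$.

Let $C_T\subset C(K)$ be the subcomplex generated as a unital algebra by the $p_{u_i}$, $p_{v_j}$, $p_{w_k}$, $q_{u_i'}$, $q_{v_j'}$, $q_{w_k'}$. Let $P_T(t)$ be the Poincar\'e series of its homology. The other generators split off as a tensor factor with zero differential. This gives
\begin{equation}\label{PK}
P_K(t)=\frac{(1+t)^8(1+t^2)^4}{(1-t)^4(1-t^2)^8}\,P_T(t)=\frac{(1+t^2)^4}{(1-t)^{12}}\,P_T(t)\ .
\end{equation}
The result of this section is the following.

\begin{theorem}\label{asymptotic}
There are a rational function $R\in\Q(t)$ and an integer $\rho\ge1$ such that
$$\lim_{t\to1}\ (1-t)^5\big(P_T(t)-R(t)\big)=2\rho\,\Big(\frac7{16}+\frac{20\sqrt5}{847}\Big)\ .$$
\end{theorem}

For the proof we first translate $C_T$ into sheaf cohomology on $\PP^3=\PP(V_0)$. We then compare this cohomology with that of line bundles on $Y$.

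\bigskip

Formula \eqref{diff} also defines a differential on
$$F:=\Q[x,y,z]\otimes\Lambda[p_{u_i},p_{v_j},q_{w_k'}]\ ,$$
where the second factor is an exterior algebra. We have $C_T=F\otimes_{\Q[x]}\Q[p_{w_1},\dots,p_{w_4}]$. If we give the twelve exterior generators homological degree one, then $F$ is a bounded chain complex of finitely generated free $\Q[x,y,z]$-modules. The differential preserves the $\Z^3$-grading $(m,\mu,\nu)$ given by
$$\begin{array}{c|c|c|c|c|c|c}
x_k&y_i&z_j&p_{u_i}&p_{v_j}&q_{w_k'}&p_{w_k}\\\hline
(1,0,0)&(0,1,0)&(0,0,1)&(1,0,1)&(1,1,0)&(2,1,1)&(-1,0,0)
\end{array}$$
The weight of an element of degree $(m,\mu,\nu)$ is $-m+2\mu+2\nu$. On $C_T$ we have $m\le16$.

For fixed $\mu,\nu\ge0$ the corresponding part of $F\otimes\C$ is a complex of graded free $\C[x]$-modules. We let $\cF_{\mu\nu}$ be the associated complex of sheaves on $\PP^3$. Its terms are finite sums of line bundles $\cO(-c)$ with $0\le c\le16$.

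\begin{lem}\label{translate}
For $n\ge1$ the homology of $C_T$ in degree $(4-n,\mu,\nu)$ has dimension $h^*(\cF_{\mu\nu}(-n))$.
\end{lem}
\begin{proof}
The $\C[x]$-module $\C[p_{w_1},\dots,p_{w_4}]$ is the graded dual of $\C[x]$. By Serre duality it is isomorphic to $\bigoplus_mH^3(\PP^3,\cO(m-4))$, with the $m$th summand in degree $m$. Hence the part of $C_T\otimes\C$ in question is obtained by applying $H^3(\PP^3,-)$ to the terms of $\cF_{\mu\nu}(-n)$. These terms are sums of line bundles of negative degree, so they have no other cohomology.
\end{proof}

\begin{lem}\label{estimate}
There are integers $\mu_0\ge0$ and $\rho\ge1$ such that the following estimates hold uniformly for $n\ge1$ and $\mu,\nu\ge0$, where $N:=n+\mu+\nu$.
\begin{enumerate}
\item If $\mu,\nu\ge\mu_0$, then $h^*(\cF_{\mu\nu}(-n))=2\rho\,|Q(n,\mu,\nu)|+O(N)$.
\item If $\mu\ge\mu_0$ or $\nu\ge\mu_0$, then $h^*(\cF_{\mu\nu}(-n))=O(N^2)$.
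\item If $\mu,\nu<\mu_0$, then $h^*(\cF_{\mu\nu}(-n))=O(N^3)$.
\end{enumerate}
\end{lem}
\begin{proof}
The third estimate concerns finitely many complexes on $\PP^3$ and is clear for any $\mu_0$.

Let $\cG^l_{\mu\nu}$ be the $l$th homology sheaf of $\cF_{\mu\nu}$. The sum $\cG^l:=\bigoplus_{\mu,\nu}\cG^l_{\mu\nu}$ is a coherent bigraded $\cO_{\PP^3}[y,z]$-module. We view it as a sheaf on $\PP^3\times V_1\times V_2$.

We first determine its support. Filter $F$ by the number of factors $q_{w_k'}$. The graded pieces are sums of shifts of the Koszul complex of the $f_i$ and $g_j$. So $\cG^l$ is supported on their common zero set. This set is the union of $\PP^3\times\{0\}$ with the total space $Z$ of the sum of the two kernel line bundles over $Y$. As a bigraded sheaf of algebras on $Y$ we have
$$\cO_Z=\bigoplus_{\mu,\nu\ge0}\cO_Y(\mu L_1+\nu L_{-1})\ .$$

The product of the ideal of $Z$ with the ideal $(y,z)$ acts nilpotently on $\cG^l$. Hence $\cG^l$ has a finite bigraded filtration in which every quotient $\cM$ is either annihilated by $(y,z)$ or is an $\cO_Z$-module. In the first case $\cM$ lives in finitely many bidegrees.

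In the second case $\cM$ is, locally on $Y$, a finitely generated bigraded module over a polynomial ring in two variables of bidegrees $(1,0)$ and $(0,1)$. The kernel and the cokernel of multiplication by the first variable are finitely generated and annihilated by it, so their $\mu$-degrees are bounded. Therefore $\cM_{\mu\nu}(L_1)\to\cM_{\mu+1,\nu}$ is an isomorphism for large $\mu$ and all $\nu$. The same holds with the roles of the two degrees exchanged.

We choose $\mu_0$ large enough for all $l$ and all quotients. If $\max(\mu,\nu)\ge\mu_0$, then $\cG^l_{\mu\nu}(-n)$ has a filtration of bounded length with quotients
$$\cE(L)\ ,\qquad L:=\mu L_1+\nu L_{-1}-nL_0\ .$$
The $\cE$ are coherent sheaves on $Y$ which depend only on $l$, $\min(\mu,\mu_0)$ and $\min(\nu,\mu_0)$. By Lemma \ref{twist} we have
\begin{equation}\label{rank}
h^p(\cE(L))=\operatorname{rk}(\cE)\,h^p(L)+O(N)\ .
\end{equation}
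Together with Proposition \ref{lines} this gives the second estimate.

Now let $\mu,\nu\ge\mu_0$. Let $\rho_l$ be the sum of the ranks of the sheaves $\cE$ which occur for $\cG^l$, and set $\rho:=\sum_l\rho_l$. The sheaf $\cG^0=\cO_{\PP^3}[y,z]/(f,g)$ surjects onto $\cO_Z$, so $\rho\ge\rho_0\ge1$.

By Proposition \ref{lines} there is a degree $p(L)$ such that $h^p(L)\le1$ for $p\ne p(L)$. By \eqref{rank} and the long exact sequences of the filtration we get
$$h^p(\cG^l_{\mu\nu}(-n))=\begin{cases}\rho_l\,h^*(L)+O(N)&p=p(L)\\O(N)&p\ne p(L)\ .\end{cases}$$
These groups form the second page of the hypercohomology spectral sequence of $\cF_{\mu\nu}(-n)$. Every differential changes $p$, and thus has rank $O(N)$. We conclude that $h^*(\cF_{\mu\nu}(-n))=\rho\,h^*(L)+O(N)$. The first estimate now follows from Proposition \ref{lines} and \eqref{square}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{asymptotic}]
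For fixed $m$ the corresponding part of $C_T$ is a complex of finitely generated graded $\Q[y,z]$-modules. So the contribution $R(t)$ of the degrees $4\le m\le16$ to $P_T(t)$ belongs to $\Q(t)$. By Lemma \ref{translate},
$$P_T(t)-R(t)=t^{-4}\sum_{n\ge1,\ \mu,\nu\ge0}h^*(\cF_{\mu\nu}(-n))\,t^{\,n+2\mu+2\nu}\ .$$

We replace each coefficient by $2\rho\,|Q(n,\mu,\nu)|$. For a given value of $N$ there are $O(N^2)$ triples in all, $O(N)$ triples with $\min(\mu,\nu)<\mu_0$, and $O(1)$ triples with $\max(\mu,\nu)<\mu_0$. By Lemma \ref{estimate} the total error is therefore
$$O\Big(\sum_NN^3t^N\Big)=O\big((1-t)^{-4}\big)\ .$$
Finally put $t=e^{-\tau}$. Since $Q$ is homogeneous of degree two, the expression $\tau^5\sum|Q(n,\mu,\nu)|\,t^{\,n+2\mu+2\nu}$ is a Riemann sum of mesh $\tau$ for the integral $J_3$ of Lemma \ref{integrals}. The integrand is continuous and decays exponentially, so the sum converges to $J_3$ as $\tau\to0$.
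\end{proof}

\part{Examples}

\section{Closed manifolds}\label{closed}

In this section we complete $K$ to a Poincar\'e duality algebra, realize it by manifolds, and prove Theorem \ref{main}.

\begin{ddd}
For $g\ge0$ let $A_g$ be the unital algebra whose basis consists of the basis of $K$ and further even elements $1$, $\omega$ and $e_l,e_l'$ for $1\le l\le g$. Its products are given by \eqref{products} and by
$$u_iu_i'=v_j'v_j=w_kw_k'=e_le_l'=\omega\ .$$
All products of basis elements which are not determined by these rules, by commutativity or by the unit are zero.
\end{ddd}

A product of three basis elements different from $1$ vanishes unless the factors are some $u_i$, $v_j$ and $w_k$. We have $(u_iv_j)w_k=u_i(v_jw_k)=(u_iw_k)v_j=T_{ijk}\,\omega$. So $A_g$ is indeed associative.

\begin{prop}\label{realize}
For every even $d\ge4$ and every $g\ge0$ there is a closed oriented $d$-manifold $N_g$ with $H^*(N_g)\cong A_g$ such that the $u_i,v_j$ form a basis of $H^1(N_g)$. For even $d\ge8$ the algebra $A_g$ is also the cohomology of a simply connected closed $d$-manifold.
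\end{prop}
\begin{proof}
Let $X$ be the $2$-complex of the presentation with generators $\alpha_i,\beta_j$ and the four relators $\prod_{i,j}[\alpha_i,\beta_j]^{T_{ijk}}$, the factors being taken in any order. Let $u_i,v_j\in H^1(X)$ be dual to the generators, and let $w_k'\in H^2(X)$ be dual to the suitably oriented $2$-cells. A relator which is a product of commutators gives a map from a closed oriented surface to $X$ which represents the corresponding cell. Evaluating on these surfaces we find
$$u_iv_j=\sum_kT_{ijk}w_k'\ ,\qquad u_iu_j=v_iv_j=0\ .$$

Let $W\simeq X$ be an oriented $(d+1)$-dimensional handlebody with one handle for each cell, and set $N_0:=\partial W$. The groups $H^*(W,N_0)\cong H_{d+1-*}(X)$ lie in degrees at least $d-1\ge3$. So we get short exact sequences
$$0\to H^r(X)\to H^r(N_0)\to H_{d-r}(X)\to0\ .$$
Let $\omega$ be the orientation class. By Poincar\'e duality we can complete the classes $1,u_i,v_j,w_k',\omega$ to a basis by classes $u_i',v_j'$ of degree $d-1$ and $w_k$ of degree $d-2$ such that the intersection pairing is that of $A_0$. For $d=4$ we use here that the $w_k'$ span a Lagrangian subspace of $H^2(N_0)$, and we choose the $w_k$ in a complementary one.

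The multiplication is determined by this pairing and by the products of three basis elements of positive degree with total degree $d$. If all three come from $X$, the product vanishes. Otherwise one of them is some $w_k$ and the other two have degree one. The formulas above then show that the product agrees with that in $A_0$. Hence $H^*(N_0)\cong A_0$. We let $N_g$ be the connected sum of $N_0$ with $g$ copies of $S^2\times S^{d-2}$.

For the last assertion we use the realization theorem of Sullivan \cite[Theorem 13.2]{Su} and Barge \cite{Ba} with vanishing Pontryagin classes. It applies to a graded rational Poincar\'e duality algebra of formal dimension $d\ge5$ which is $\Q$ in degree zero and vanishes in degree one, and whose middle form is hyperbolic if $4$ divides $d$. Every such algebra is the cohomology of a simply connected closed smooth $d$-manifold.

For even $d\ge8$ we grade $A_g$ by $|u_i|=|v_j|=3$, $|w_k|=d-6$, $|e_l|=2$ and $|\omega|=d$, and we give the primed elements the complementary degrees. All hypotheses hold. In particular, the unprimed basis elements of degree $d/2$ span a Lagrangian subspace for the middle form.
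\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $M$ be one of the manifolds of Proposition \ref{realize} for $g=5$. Write $A:=A_5=\Q1\oplus A^\circ$, where $A^\circ$ is spanned by the other basis elements, and let $\bar A:=A^\circ/\Q\omega$. By Theorem \ref{knudsen} and Lemmas \ref{unit} and \ref{top} we have
\begin{equation}\label{compare}
0\le P_M(t)-(1+t^2)P_{\bar A}(t)\le\frac{2\,h_{\bar A}(t)}{1-t}\ .
\end{equation}

The algebra $\bar A$ is the product of $K$ with a purely even algebra $E$ of dimension $10$ with zero multiplication. Hence $\cH(\bar A)=\cH(K)\otimes C(E)$. With \eqref{PK} this gives
$$(1+t^2)P_{\bar A}(t)=\phi(t)P_T(t)\ ,\qquad\phi(t):=\frac{(1+t^2)^{15}}{(1-t)^{22}}\ .$$
On the other hand $(C(E),\delta)$ is a polynomial de Rham complex, and its homology is $\Q$ in weight zero. By the K\"unneth formula and \eqref{trivial} we get $h_{\bar A}=h_K=O((1-t)^{-24})$. So \eqref{compare} becomes
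$$P_M(t)=\phi(t)P_T(t)+O\big((1-t)^{-25}\big)\ .$$

Theorem \ref{asymptotic} now implies
$$\lim_{t\to1}\ (1-t)^{27}\big(P_M(t)-\phi(t)R(t)\big)=2^{16}\rho\,\Big(\frac7{16}+\frac{20\sqrt5}{847}\Big)\notin\Q\ .$$
If $P_M(t)$ were rational, then it would belong to $\Q(t)$ since it has integer coefficients. But a finite limit at $t=1$ of an element of $\Q(t)$ is a rational number. Thus $P_M(t)$ is not rational.

If $P_M(s,t)$ were rational, then the Hankel matrix of its coefficients as a series in $t$ would have finite rank. These coefficients are polynomials in $s$, and the rank would remain finite at $s=1$. By Kronecker's criterion $P_M(t)$ would then be rational.

Finally, $P_M(t)$ has integer coefficients and converges in the open unit disc by \eqref{trivial}. By the P\'olya--Carlson theorem \cite{Car} such a series is either rational or has the unit circle as a natural boundary.
\end{proof}

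\begin{rem}
The classes $e_l,e_l'$ have two purposes. One pair allows us to apply Lemma \ref{top}. All five pairs together raise the order of the irrational term above the order of the error in \eqref{compare}, which does not depend on $g$. The resulting manifolds have total Betti number $36$.
\end{rem}

\section{Open manifolds}\label{open}

By removing a graph from $N_1$ we can discard the unit and the classes $v_j$. Only the first sum in \eqref{diff} then survives, and the calculation becomes exact.

\begin{proof}[Proof of Theorem \ref{explicit}]
Let $d\ge4$ be even. Choose an embedded wedge of four circles $\Gamma\subset N_1$ which represent $\beta_1,\dots,\beta_4$, and set $M:=N_1\setminus\Gamma$. The restriction $H^*(N_1)\to H^*(\Gamma)$ is surjective. Hence $H_c^*(M)=H^*(N_1,\Gamma)$ is its kernel. This is the ideal of $A_1$ spanned by all basis elements other than $1$ and the $v_j$.

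Lemma \ref{top} applies to this algebra. Modulo $\omega$ the only remaining products are the $u_iw_k$. Let $C'$ be the complex generated by the $p_{u_i}$, $p_{w_k}$, $q_{v_j'}$ with the differential $\sum_if_i\partial_{u_i}$, and let $P'(t)$ be the Poincar\'e series of its homology. The other generators split off. There are eight odd and six even ones of weight one, and ten odd and eight even ones of weight two. We get
$$P_M(t)=(1+t)\,\frac{(1+t)^8(1+t^2)^{10}}{(1-t)^6(1-t^2)^8}\,P'(t)=\frac{(1+t)(1+t^2)^{10}}{(1-t)^{14}}\,P'(t)\ .$$

We grade $C'$ by $(m,\nu)$ as in Section \ref{tensor}. Now $m\le4$. The part with $m=4$ is $p_{u_1}\cdots p_{u_4}\Q[z]$ with zero differential. It contributes $t^4/(1-t^2)^4$. The part with $\nu=0$ is $\Q[p_{w_1},\dots,p_{w_4}]$ and contributes $1/(1-t)^4$.

It remains to consider $m=4-n$ with $n,\nu\ge1$. As in Lemma \ref{translate}, the homology has dimension $h^*(\cF'_\nu(-n))$, where $\cF'_\nu$ is the part of $z$-degree $\nu$ of the Koszul complex of $f_1,\dots,f_4$ over $\cO_{\PP^3}[z]$. The matrix $(\sum_kT_{ijk}x_k)_{ij}$ has rank at least $3$ everywhere on $\PP^3$. So locally, after changes of bases, the $f_i$ become $z_1,z_2,z_3,\theta z_4$, where $\theta$ is a local equation of $Y$. This is a regular sequence. Consequently $\cF'_\nu$ is a resolution of $\cO_Y(\nu L_{-1})$.

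By Proposition \ref{lines} and \eqref{square} the homology in degree $(4-n,\nu)$ has dimension
$$h^*(\nu L_{-1}-nL_0)=2\,|n^2-3n\nu+\nu^2+1|\ .$$
Its weight is $n+2\nu-4$. This proves the formula.

As in the proof of Theorem \ref{asymptotic} we can read the double sum as a Riemann sum. We obtain
$$\lim_{t\to1}\ (1-t)^4P'(t)=1+\frac1{16}+2J_2\ ,$$
with $J_2$ as in Lemma \ref{integrals}. This number is irrational, so neither $P'(t)$ nor $P_M(t)$ is a rational function.
\end{proof}

\appendix
\part{Appendix}

\section{Twists of coherent sheaves}

The following estimate is standard, compare \cite{Ku}. We fix a norm on $\Lambda\otimes\R$.

\begin{lem}\label{twist}
Let $\cE$ be a coherent sheaf of rank $r$ on $Y$. For all $p$ and $L\in\Lambda$ we have $h^p(\cE(L))=r\,h^p(L)+O(1+\|L\|)$.
\end{lem}
\begin{proof}
Assume first that $r=0$. Then $\cE$ has a finite filtration whose quotients are either of finite length or torsion-free of rank one on an integral curve. A sheaf of the second kind embeds, with cokernel of finite length, into the direct image of a line bundle on the normalization. After twisting by $L$ this line bundle has degree $O(1+\|L\|)$. The assertion follows from Riemann--Roch for curves.

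In general choose $a\ge0$ such that $\cE(aL_0)$ is globally generated. Then $\cO_Y(-aL_0)^r$ admits injections into $\cE$ and into $\cO_Y^r$ whose cokernels have rank zero. We conclude by the first case and the long exact sequences.
\end{proof}

\section{Two integrals}

\begin{lem}\label{integrals}
We have
\begin{align*}
J_2&:=\int_{[0,\infty)^2}|Q(n,0,\nu)|\,e^{-n-2\nu}\,dn\,d\nu=\frac12+\frac{10\sqrt5}{121}\ ,\\
J_3&:=\int_{[0,\infty)^3}|Q(n,\mu,\nu)|\,e^{-n-2\mu-2\nu}\,dn\,d\mu\,d\nu=\frac7{16}+\frac{20\sqrt5}{847}\ .
\end{align*}
\end{lem}
\begin{proof}
We write $|Q|=Q+2Q_-$ with $Q_-:=\max(-Q,0)$. Integrating monomials shows that $Q$ contributes $1/2$ to $J_2$ and $7/16$ to $J_3$.

Put $a:=\mu+\nu$, $b:=|\mu-\nu|$ and $\gamma:=\sqrt5/2$. Then
$$Q=\big(n-\tfrac32a\big)^2-\gamma^2b^2\ .$$
Since $\gamma b\le\frac32a$, the interval of those $n$ for which $Q<0$ is contained in $[0,\infty)$. Therefore
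$$\int_0^\infty Q_-\,e^{-n}\,dn=e^{-3a/2}\,G(b)\ ,\qquad G(b):=4\big(\gamma b\cosh(\gamma b)-\sinh(\gamma b)\big)\ .$$
The Laplace transform of $G$ at $7/2$ is
$$\int_0^\infty G(b)\,e^{-7b/2}\,db=\frac{8\gamma^3}{(49/4-\gamma^2)^2}=\frac{5\sqrt5}{121}\ .$$
For $\mu=0$ we have $a=b=\nu$, so this is the integral of $Q_-$ in the case of $J_2$. In the case of $J_3$ the integral of $Q_-$ is
$$\int_0^\infty G(b)\int_b^\infty e^{-7a/2}\,da\,db=\frac27\cdot\frac{5\sqrt5}{121}=\frac{10\sqrt5}{847}\ .\qedhere$$
\end{proof}

\end{document}
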